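\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\UT}{\operatorname{UT}}

\begin{document}

\title[Amalgams, $p$-RAAGs and a Tits alternative]{Quadratic pro-$p$ groups: amalgams, $p$-RAAGs and a Tits alternative}
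\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated pro-$p$ group contains a free non-abelian pro-$p$ subgroup whenever its graded group algebra has exponential growth. This extends Zelmanov's theorem on Golod--Shafarevich groups. It yields the Tits alternative conjectured by Quadrelli, Snopce and Vannacci for all groups with Koszul cohomology.

We also give the definitive form of two of their theorems. Under their hypotheses we find a necessary and sufficient condition for an amalgam of quadratic pro-$p$ groups to be quadratic, and we show that it is not automatic. We then prove that a generalised right angled Artin pro-$p$ group, on any graph, is quadratic if and only if it is torsion-free.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Galois-theoretic background}
A pro-$p$ group $G$ is called \emph{quadratic} if the algebra $H^\bullet(G)=H^\bullet(G,\F_p)$ is quadratic. We call it \emph{Koszul} if this algebra is Koszul. By the Rost--Voevodsky Theorem, the maximal pro-$p$ Galois group of a field with a primitive $p$-th root of unity is quadratic, and Positselski \cite{Pos} has conjectured that it is Koszul. One would like to know how much of the behaviour of these Galois groups is explained by their cohomology alone.

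Quadrelli, Snopce and Vannacci \cite{QSV} took up this question. They studied free constructions, introduced the family of $p$-RAAGs, and conjectured a Tits alternative for quadratic groups. We return to these three topics. References to \cite{QSV} follow the numbering of the arXiv version.

\subsection{Main results}
We begin with amalgams. For a connected graded $\F_p$-algebra $A$, write $\Tor_n(A)=\Tor_n^A(\F_p,\F_p)$.

\begin{thmABC}\label{thm:amalgam}
Let $G=G_1\amalg_H G_2$ be a proper amalgam, where $G_1,G_2,H$ are finitely generated quadratic pro-$p$ groups. Suppose that, for $i=1,2$,
\begin{itemize}
\item[(i)] $\res^1_{G_i,H}$ is surjective;
\item[(ii)] $\ker(\res^2_{G_i,H})=\ker(\res^1_{G_i,H})\cdot H^1(G_i)$.
\end{itemize}
Then $G$ is quadratic if and only if
\begin{itemize}
\item[(iii)] the map $\Tor_3(H^\bullet(G_1))\oplus\Tor_3(H^\bullet(G_2))\to\Tor_3(H^\bullet(H))$ induced by restriction is surjective.
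\end{itemize}
For every $p$ there is a proper amalgam which satisfies {\rm(i)} and {\rm(ii)} but not {\rm(iii)}.
\end{thmABC}

In \cite[Thm.~B]{QSV} it is stated that (i) and (ii) suffice, so that statement has to be corrected. Condition (iii) does hold in the applications to $p$-RAAGs made there (Remark~\ref{rem:section}). In related work, Leoni, Mart\'inez-P\'erez and Weigel \cite{LMW} compute the Zassenhaus Lie algebra of an amalgam when that of $H$ embeds in those of both factors. No such assumption is made here.

Next, let $\Gamma=(\calG,f)$ be a \emph{$p$-graph}. Thus $\calG$ is a finite simple graph with a chosen orientation, and each edge $e$ has labels $f_1(e),f_2(e)\in p\Z_p$ (in $4\Z_2$ if $p=2$). The associated \emph{$p$-RAAG} $G_\Gamma$ is the pro-$p$ group generated by the vertices, with a relation
\[
[u,v]=u^{f_1(e)}v^{f_2(e)}
\]
for each edge $e=(u,v)$. Let $\mathbf E(\calG)$ be the exterior algebra on symbols $\alpha_v$, one for each vertex, modulo the products $\alpha_u\alpha_v$ with $u,v$ not adjacent. Let $\mathbf R(\calG)$ be the free $\F_p$-algebra on the vertices, modulo the commutators of adjacent vertices. We write $\gr\F_p[[G]]=\bigoplus_n I^n/I^{n+1}$, where $I$ is the augmentation ideal.

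\begin{thmABC}\label{thm:raag}
For a $p$-graph $\Gamma=(\calG,f)$ the following are equivalent.
\begin{itemize}
\item[(a)] $G_\Gamma$ is quadratic.
\item[(b)] $G_\Gamma$ is torsion-free.
\item[(c)] $G_\Delta$ is torsion-free for every triangle $\Delta$ of $\Gamma$.
\item[(d)] $H^\bullet(G_\Gamma)\cong\mathbf E(\calG)$ and $\gr\F_p[[G_\Gamma]]\cong\mathbf R(\calG)$.
\end{itemize}
When they hold, both algebras in {\rm(d)} are Koszul, and $G_{\Gamma'}$ embeds in $G_\Gamma$ for every full $p$-subgraph $\Gamma'$. They hold for every non-degenerate $p$-RAAG.
\end{thmABC}

Quadraticity was proved in \cite[Thms.~F and~H]{QSV} for triangle-free graphs and for non-degenerate $p$-RAAGs on chordal graphs. The torsion-free case, the non-degenerate case and the Koszulity of $\gr\F_p[[G_\Gamma]]$ were left open there. Certain groups with relations of the special form $uvu^{-1}=v^\ell$ were treated later in \cite{BQW,LMW}, and graph products in \cite{Ham}. Theorem~\ref{thm:raag} covers all graphs and all labels. Its proof is a short application of a theorem of Positselski and Vishik \cite{PV}.

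Our principal results concern free subgroups. For a finitely generated pro-$p$ group $G$, let $G_{(n)}$ denote the Zassenhaus filtration, and put
\[
\lambda(G)=\lim_{n\to\infty}\bigl(\dim I^n/I^{n+1}\bigr)^{1/n}.
\]

\begin{thmABC}\label{thm:growth}
Let $G$ be a finitely generated pro-$p$ group, and let $r,N\geq1$ be integers with $r<\lambda(G)^N$. Then the $r$-tuples in $G_{(N)}$ which freely generate a free pro-$p$ group form a dense $G_\delta$ subset of $G_{(N)}\times\dots\times G_{(N)}$. In particular, if $\lambda(G)>1$, then $G$ contains a free non-abelian pro-$p$ subgroup.
\end{thmABC}

Zelmanov \cite{Zel} proved that Golod--Shafarevich pro-$p$ groups contain free non-abelian pro-$p$ subgroups; see \cite[Thm.~7.1]{Ersh} for generalised Golod--Shafarevich groups. All these groups have $\lambda(G)>1$, whereas Theorem~\ref{thm:growth} asks for no information on the relations of $G$. The bound on $r$ cannot be multiplied by a constant larger than $1$. Indeed, a free pro-$p$ group of rank $d$ has $\lambda=d$, and its generating $(d+1)$-tuples form a non-empty open set.

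Conjecture~J of \cite{QSV} predicts that a finitely generated quadratic pro-$p$ group is uniform or has a free non-abelian pro-$p$ subgroup. It was verified there for $p$-RAAGs, for groups with at most three generators, and for mild groups under additional conditions.

\begin{thmABC}\label{thm:tits}
Let $G\neq1$ be a finitely generated Koszul pro-$p$ group. If $p=2$, assume that $\alpha^2=0$ for all $\alpha\in H^1(G)$. Then either $G$ is uniform, or
\[
\lambda(G)\geq \frac{\mathrm d(G)}{\cd(G)}>1
\]
and $G$ contains a free non-abelian pro-$p$ subgroup.
\end{thmABC}

Mild quadratic groups are Koszul \cite[Thm.~1.3]{MPQT}, so the conjecture holds for all of them. We do not prove the conjecture in full: it remains open for quadratic groups which are not Koszul. Such groups exist (Example~\ref{ex:nonkoszul}). By Theorem~\ref{thm:growth}, a counterexample would have $\lambda(K)\leq1$ for every finitely generated subgroup $K$.

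\subsection{The prime 2}
Theorems~\ref{thm:amalgam}--\ref{thm:growth} hold as stated for $p=2$. The hypothesis $\alpha^2=0$ in Theorem~\ref{thm:tits} is the standing assumption of \cite{QSV}. Without it, a finitely generated Koszul pro-$2$ group is $2$-adic analytic or contains a free non-abelian pro-$2$ subgroup (Corollary~\ref{cor:rational}).

\subsection{Organisation of the paper}
Section~\ref{sec:prelim} collects the results that we quote. Theorem~\ref{thm:amalgam} is proved in Section~\ref{sec:amalgam}, and Theorem~\ref{thm:raag} in Section~\ref{sec:raag}. Section~\ref{sec:free} contains the proofs of Theorems~\ref{thm:growth} and~\ref{thm:tits}; it is independent of the two sections before it.

\section{Preliminaries}\label{sec:prelim}

Subgroups are closed, homomorphisms are continuous, and generation is topological. We write $\mathrm d(G)=\dim H^1(G)$.

\subsection{Quadratic and Koszul algebras}
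We refer to \cite[Ch.~1--2]{PP}. Let $A$ be a connected graded $\F_p$-algebra. The spaces $\Tor_n(A)$ are the homology of the reduced bar complex $\mathcal B_n(A)=A_+^{\otimes n}$. They have an internal grading and vanish in internal degrees below $n$.

If $A$ is generated in degree $1$, then it is quadratic if and only if $\Tor_2(A)$ is concentrated in degree $2$. It is \emph{Koszul} if $\Tor_n(A)$ is concentrated in degree $n$ for all $n$. In that case the quadratic dual $A^!$ is Koszul, $\operatorname{Ext}_{A^!}(\F_p,\F_p)\cong A$, and the Hilbert series satisfy $h_{A^!}(t)=1/h_A(-t)$.

The algebras $\mathbf E(\calG)$ and $\mathbf R(\calG)$ are Koszul and dual to each other \cite{Fro,BHS}.

\subsection{Cohomology and the graded group algebra}
Let $G$ be a finitely generated pro-$p$ group. Then $G_{(n)}=\{g\mid g-1\in I^n\}$, and these subgroups form a base of open neighbourhoods of $1$. The sequence $\dim I^n/I^{n+1}$ is submultiplicative. Hence $\lambda(G)$ exists and
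\begin{equation}\label{eq:fekete}
\dim I^n/I^{n+1}\geq\lambda(G)^n\qquad\text{for all }n.
\end{equation}

Let $Q(G)$ be the quadratic algebra generated by $H^1(G)$ whose space of relations is the kernel of the cup product $H^1(G)^{\otimes2}\to H^2(G)$. There is a natural map $Q(G)\to H^\bullet(G)$, and $G$ is quadratic exactly when it is bijective.

Suppose that $G$ is the quotient of the free pro-$p$ group $F$ on $x_1,\dots,x_d$ by relators
\[
r_s\equiv\prod_{i<j}[x_i,x_j]^{a_{ij}^s}\pmod{F_{(3)}}.
\]
Suppose also that the bivectors $\sum_{i<j} a^s_{ij}\,x_i\wedge x_j$ are linearly independent over $\F_p$, and let $\Omega$ be their span. Then, by \cite[Prop.~3.9.13]{NSW},
\begin{equation}\label{eq:hull}
Q(G)=\textstyle\bigwedge^\bullet H^1(G)/(\Omega^\perp),\qquad Q(G)_2\cong H^2(G).
\end{equation}

The next result is the main theorem of \cite[\S3]{PV}. Its last assertion is established in the course of the proof there, in the dual language of coalgebras.

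\begin{theorem}[Positselski--Vishik]\label{thm:PV}
Let $G$ be a finitely generated pro-$p$ group. Assume that $Q(G)$ is Koszul, and that $Q(G)\to H^\bullet(G)$ is bijective in degree $2$ and injective in degree $3$. Then $H^\bullet(G)\cong Q(G)$ and $\gr\F_p[[G]]\cong Q(G)^!$.
\end{theorem}

\subsection{Uniform groups}
A pro-$p$ group $G$ is \emph{powerful} if $[G,G]\leq G^p$ (or $[G,G]\leq G^4$ if $p=2$). A finitely generated powerful group is \emph{uniform} if and only if it is torsion-free \cite[Thm.~4.5]{DDMS}.

We use two theorems of Lazard \cite{Laz}. First, a uniform group $G$ has $H^\bullet(G)\cong\bigwedge^\bullet H^1(G)$; see also \cite[Thm.~5.1.5]{SW}. Second, a finitely generated pro-$p$ group is $p$-adic analytic if $\dim I^n/I^{n+1}$ is bounded by a polynomial in $n$; see also \cite[Ch.~12]{DDMS}.

\section{Amalgams of quadratic pro-$p$ groups}\label{sec:amalgam}

\subsection{The criterion}
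An amalgam is \emph{proper} if both factors embed in it. It then has a Mayer--Vietoris sequence, and
\[
\cd(G)\leq\max\{\cd(G_1),\cd(G_2),\cd(H)+1\};
\]
see \cite[Prop.~9.2.13]{RZ}.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:amalgam}}]
Put $A_i=H^\bullet(G_i)$ and $B=H^\bullet(H)$. By (i) the maps $A_i\to B$ are onto. Let $J_i$ be the kernel and $V_i$ its part of degree $1$. By (ii), $A_i/(V_i)\to B$ is bijective in degrees at most $2$. Both algebras are quadratic, so it is an isomorphism. Graded commutativity now gives $J_i=V_iA_i=A_iV_i$.

By the Mayer--Vietoris sequence, $H^\bullet(G)$ is the fibre product $C=A_1\times_BA_2$. Regard $J_1,J_2$ as ideals of $C$. Then $J_1J_2=J_2J_1=0$ and $J_i=V_iC=CV_i$. The subalgebra generated by $C_1$ maps onto both $A_1$ and $A_2$. It therefore contains $J_2$, and so equals $C$.

Let $P=\mathcal B(A_1)\times_{\mathcal B(B)}\mathcal B(A_2)$, and choose a graded vector space decomposition $C_+=J_1\oplus J_2\oplus S$. One sees that $\mathcal B(C)\to P$ is onto. Its kernel $K$ is the sum of those tensor products of the three summands in which both $J_1$ and $J_2$ occur. Thus $K_1=0$ and $K_2=(J_1\otimes J_2)\oplus(J_2\otimes J_1)$.

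Let $a\in J_1$ and $b\in J_2$, or conversely, and let $c\in C_+$. The elements $c\otimes a\otimes b$ and $a\otimes b\otimes c$ of $K_3$ have boundaries $\pm ca\otimes b$ and $\pm a\otimes bc$. Hence $H_2(K)$ is a quotient of $(V_1\otimes V_2)\oplus(V_2\otimes V_1)$, which lies in internal degree $2$. It follows that $\Tor_2(C)\cong H_2(P)$ in every internal degree $j\geq3$.

The exact sequence $0\to P\to\mathcal B(A_1)\oplus\mathcal B(A_2)\to\mathcal B(B)\to0$ gives an exact sequence
\[
\Tor_3(A_1)\oplus\Tor_3(A_2)\to\Tor_3(B)\to H_2(P)\to\Tor_2(A_1)\oplus\Tor_2(A_2).
\]
The last term vanishes in degrees $j\geq3$, and $\Tor_3(B)$ vanishes in degrees $j<3$. So the part of $\Tor_2(C)$ of degree at least $3$ is the cokernel of the map in (iii). This proves the equivalence. The last assertion is Example~\ref{ex:counter}.
\end{proof}

\begin{remark}\label{rem:section}
Condition (iii) holds if one of the maps $A_i\to B$ has a section as a map of graded algebras. This is the case if $H$ is a retract of $G_i$. It is also the case for the map $\mathbf E(\calG)\to\mathbf E(\calG')$ attached to a full subgraph. The proof of \cite[Thm.~B]{QSV} assumes that the relations of $B$ continue to hold in $A_i$, which amounts to the existence of such sections.
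\end{remark}

\subsection{Two examples}

\begin{example}[\textbf{Condition (iii) can fail}]\label{ex:counter}
Let
\[
G_1=\langle x,y,z,w,t\mid [x,z]=[x,w]=1,\ [x,y]=[z,w]\rangle,\qquad H=\langle x,\,yt^p\rangle .
\]
The group $G_1$ is the free product of $\langle t\rangle$ and a semidirect product $F(y,z,w)\rtimes\langle x\rangle$, so $\cd(G_1)\leq2$. Let $\xi,\upsilon,\zeta,\omega,\tau$ be the basis of $H^1(G_1)$ dual to the generators. By \eqref{eq:hull}, $Q(G_1)$ is the exterior algebra modulo the relations
\[
\tau\cdot H^1(G_1)=0,\qquad \upsilon\zeta=\upsilon\omega=0,\qquad \xi\upsilon+\zeta\omega=0.
\]
These kill every cubic monomial. Hence $G_1$ is quadratic, and $H^2(G_1)$ has basis $\xi\zeta,\xi\omega,\zeta\omega$.

Killing $y,z,w$ maps $G_1$ onto the free pro-$p$ group on $x,t$. It maps $H$ onto $\langle x,t^p\rangle$, which is free of rank $2$. So $H$ is free of rank $2$. The map $\res^1_{G_1,H}$ is onto, with kernel spanned by $\zeta,\omega,\tau$. This kernel generates all of $H^2(G_1)$, so (i) and (ii) hold.

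Let $G=G_1\amalg_HG_1$ be the double. It is proper, because the folding map $G\to G_1$ is injective on each factor. Hence $H^3(G)=0$.

Mark the generators of the second factor with primes, and eliminate $x'=x$ and $y'=yt^p(t')^{-p}$. Then \eqref{eq:hull} applies to $G$, with $\Omega$ spanned by
\[
x\wedge z,\quad x\wedge w,\quad x\wedge z',\quad x\wedge w',\quad x\wedge y-z\wedge w,\quad x\wedge y-z'\wedge w'.
\]
All contractions of the non-zero trivector $x\wedge(z\wedge w-z'\wedge w')$ lie in $\Omega$. So it annihilates $\Omega^\perp\wedge H^1(G)$, and $Q(G)_3\neq0$. Therefore $G$ is not quadratic.
\end{example}

\begin{example}[\textbf{A quadratic group which is not Koszul}]\label{ex:nonkoszul}
With the same $G_1$ and $H$, let $G=G_1\amalg_H(H\times\langle s\rangle)$, where $\langle s\rangle\cong\Z_p$. Both factors embed in $G_1\times\langle s\rangle$, so the amalgam is proper, and $\cd(G)=2$. Conditions (i) and (ii) hold, and so does (iii) by Remark~\ref{rem:section}. Thus $G$ is quadratic.

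The algebra $H^\bullet(G)^!$ is the enveloping algebra of the graded Lie algebra
\[
\mathfrak g=\langle x,y,z,w,t,s\mid [x,z],\ [x,w],\ [x,y]-[z,w],\ [s,x],\ [s,y]\rangle .
\]
We have $[x,[x,y]]=0$ in $\mathfrak g$. So the subalgebra $\mathfrak h$ generated by $x,y$ is not free, and $H_2(\mathfrak h)\neq0$. The subalgebra $\mathfrak h\times\F_ps$ then has non-zero $H_3$, and so $U(\mathfrak g)$ has global dimension at least $3$. If $G$ were Koszul, this dimension would be $2$.

Hence $G$ is not Koszul, and by \cite[Thm.~1.3]{MPQT} it is not mild. This gives a negative answer to the question in \cite[\S5.3]{QSV} of whether quadratic groups of cohomological dimension $2$ are mild.
\end{example}

\section{Quadratic $p$-RAAGs}\label{sec:raag}

Following \cite{QSV}, the group $G_\Gamma$ is \emph{non-degenerate} if labelled edges can be added to $\Gamma$ so as to obtain the $p$-graph of a uniform group. In particular, it then has a torsion-free quotient with the same number of generators.

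\begin{lemma}\label{lem:triangle}
Suppose that $G_\Gamma$ has a torsion-free quotient $\bar G$ with $\mathrm d(\bar G)=\mathrm d(G_\Gamma)$. Then $G_\Delta$ is uniform for every triangle $\Delta$ of $\Gamma$.
\end{lemma}

\begin{proof}
By its presentation, $G_\Delta$ is powerful and $3$-generated. Its image $K$ in $\bar G$ is powerful and torsion-free, hence uniform. The vertices are independent modulo the Frattini subgroup of $\bar G$, so $\mathrm d(K)=3$. For every $n$ we get
\[
|G_\Delta:G_\Delta^{p^n}|\leq p^{3n}=|K:K^{p^n}|.
\]
Therefore $G_\Delta\to K$ is an isomorphism.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:raag}}]
Each defining relator is congruent to the corresponding commutator $[u,v]$ modulo $F_{(3)}$. By \eqref{eq:hull}, $Q(G_\Gamma)=\mathbf E(\calG)$, and this algebra maps isomorphically onto $H^\bullet(G_\Gamma)$ in degrees at most $2$.

Clearly (d) implies (a). If (a) holds, then $\cd(G_\Gamma)$ is finite, which gives (b). By Lemma~\ref{lem:triangle}, condition (c) follows from (b), and also from non-degeneracy.

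Assume (c). The space $\mathbf E(\calG)_3$ has a basis consisting of the products $\alpha_\Delta=\alpha_u\alpha_v\alpha_w$, where $\Delta=\{u,v,w\}$ runs over the triangles. Pull back along the natural map $G_\Delta\to G_\Gamma$, which need not yet be known to be injective. This kills $\alpha_{\Delta'}$ for every $\Delta'\neq\Delta$. It does not kill $\alpha_\Delta$, because $G_\Delta$ is uniform and its cohomology is the exterior algebra on $\alpha_u,\alpha_v,\alpha_w$. Hence $\mathbf E(\calG)_3\to H^3(G_\Gamma)$ is injective, and Theorem~\ref{thm:PV} gives (d).

Finally, condition (c) passes to a full $p$-subgraph $\Gamma'=(\calG',f')$. The map $\mathbf R(\calG')\to\mathbf R(\calG)$ is split injective. So $\F_p[[G_{\Gamma'}]]\to\F_p[[G_\Gamma]]$ is injective on associated graded algebras, and is therefore injective.
\end{proof}

\section{Growth and free subgroups}\label{sec:free}

The proof of Theorem~\ref{thm:growth} has three parts. Exponential growth first provides many non-zero products of commutators, indexed by Lyndon words. These are then used to produce arbitrary unitriangular groups as sections of $G$. A Baire category argument assembles the sections into a free subgroup.

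The aim of producing enough finite sections is in the spirit of \cite{Zel}. Testing identities on ordered products of Lyndon words is a method from PI-theory which goes back to Shirshov. Belov and Mikhailov \cite{BM} used word combinatorics to find free Lie subalgebras in automata algebras of exponential growth.

\subsection{Lyndon words in languages of exponential growth}
Let $\Sigma$ be a finite totally ordered alphabet, and order words lexicographically. A non-empty word is \emph{Lyndon} if it is smaller than each of its non-empty proper suffixes. We need two facts from \cite[Ch.~5]{Lot}.
\begin{itemize}
\item[(L1)] If $u<v$ are Lyndon words, then $uv$ is Lyndon. In particular $uv<vu$.
\item[(L2)] Each Lyndon word $v$ has a bracketing whose expansion in $\F_p\langle\Sigma\rangle$ is $v$ plus a linear combination of larger words of the same length.
\end{itemize}

From ergodic theory we use the variational principle and Birkhoff's theorem \cite{Wal}, together with Pinsker's formula \cite{Gla}. The latter says the following. If $(x_i)$ is a stationary finite-valued process and $(\omega_i)$ is a finite-valued factor of it, then their entropies satisfy
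\begin{equation}\label{eq:pinsker}
H\bigl(x_{-1}\mid (x_i)_{i\geq0},(\omega_i)_{i\in\Z}\bigr)=h(x)-h(\omega).
\end{equation}

\begin{lemma}\label{lem:words}
Let $\mathcal L$ be a set of words over $\Sigma$ which is closed under taking factors and has at least $e^{hn}$ words of each length $n$. Let $0<\eta<h$. Then there are integers $0=t_0<t_1<\cdots$ and non-empty sets $T_j\subseteq\mathcal L$ of words of length $t_j$, with the following properties.
\begin{itemize}
\item[(a)] If $i<j$, every word in $T_j$ has the form $vw$, with $w\in T_i$ and $v$ Lyndon.
\item[(b)] If $w\in T_i$, then for all large $j$ at least $e^{\eta t_j}$ words of $T_j$ end in $w$.
\end{itemize}
\end{lemma}

\begin{proof}
For a sequence $x$ we write $x[a,b)=x_a\cdots x_{b-1}$.

\smallskip\noindent\emph{Step 1: an invariant measure.}
Let $X\subseteq\Sigma^\Z$ be the subshift of sequences all of whose factors lie in $\mathcal L$. Let $q_m$ be the number of words of length $m$ which occur in $X$. By compactness, for each $m$ there is $c$ with the following property: a factor of length $m$ of a word in $\mathcal L$ occurs in $X$ if it lies at distance at least $c$ from both ends. Hence
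\[
e^{hn}\leq|\Sigma|^{2c+m}q_m^{n/m}\qquad\text{for all }n,
\]
and so $q_m\geq e^{hm}$. By the variational principle, $X$ carries an ergodic invariant probability measure $\mu$ of entropy $h_\mu>\eta$. Replace $X$ by the support of $\mu$.

\smallskip\noindent\emph{Step 2: blocks.}
The decomposition used here is familiar from $\beta$-shifts. Let $z=z_0z_1\cdots$ be the lexicographically least of the sequences $x_0x_1\cdots$ with $x\in X$. A word of length $s$ which occurs in $X$ is then at least $z[0,s)$. Call $i\in\Z$ a \emph{cut} of $x$ if $x[i-s,i)\neq z[0,s)$ for every $s\geq1$.

We first show that cuts exist. Put
\[
\pi(x)=\max\{z_s\mid s\geq0,\ x[-s,0)=z[0,s)\}.
\]
The minimality of $z$ gives $x_0\geq\pi(x)$. If $1$ is not a cut, then $x_0=z_s$ for one of the indices $s$ in this maximum, so $x_0=\pi(x)$. As $h_\mu>0$, the letter $x_0$ is not almost surely a function of the past. So $1$ is a cut with positive probability. By ergodicity, almost every $x$ has infinitely many cuts in both directions. We call the interval $[i,i')$ between two consecutive cuts a \emph{block}.

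Let $[i,i')$ be a block. We claim that
\begin{equation}\label{eq:block}
x[j,i')>z[0,i'-j)\quad\text{for }i\leq j<i',\qquad\quad x[i,i'-1)=z[0,i'-i-1).
\end{equation}
The inequality holds because $i'$ is a cut. For the equality, let $k>i$ be least such that $x[i,k)$ is not a prefix of $z$. Then $k\leq i'$, and it is enough to show that $k$ is a cut. If $j<i$, then $x[j,k)$ is not a prefix of $z$, because $i$ is a cut. If $i\leq j<k$, then $x[j,k)$ agrees with $z[j-i,k-i)$ except in the last letter, where it is larger. Thus $x[j,k)>z[j-i,k-i)\geq z[0,k-j)$. This proves \eqref{eq:block}.

We deduce the following.
\begin{itemize}
\item[$(*)$] If $a<b$ are cuts, and the first block in $[a,b)$ is longer than all the others, then $x[a,b)$ is Lyndon.
\end{itemize}
Indeed, let $a<j<b$, and let $i'$ be the first cut after $j$. Then $i'-j$ is less than the length of the first block. So \eqref{eq:block} gives $x[j,i')>z[0,i'-j)=x[a,a+i'-j)$.

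Every prefix of $z$ occurs with positive probability, and an occurrence has no cut in its interior. Hence almost every $x$ has arbitrarily long blocks to the left of $0$.

\smallskip\noindent\emph{Step 3: fixing the long blocks.}
Given $K$, call a block \emph{long} if its length is at least $K$. Put $\omega_i=1$ if $i$ is the first position of a long block, $\omega_i=2$ if $i$ is any other position of a long block, and $\omega_i=0$ otherwise. As $K\to\infty$, the probability that $\omega_0\neq0$ tends to $0$. So we may fix $K$ such that
\[
h':=h_\mu-h(\omega)\geq h_\mu-H(\omega_0)>\eta .
\]

Let $\mathcal F$ be the $\sigma$-algebra generated by all the $\omega_i$ and by the $x_i$ with $i\geq0$. Let $\varphi(x)=-\log\mu(x_{-1}\mid\mathcal F)$, which has mean $h'$ by \eqref{eq:pinsker}. By the chain rule, $-\log\mu(x[-t,0)\mid\mathcal F)$ is the sum of the values of $\varphi$ at $t$ consecutive shifts of $x$. By Birkhoff's theorem it is almost surely $(h'+o(1))t$.

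Let $\nu$ be a typical conditional measure of $\mu$ with respect to $\mathcal F$. Then $\nu$-almost all $x$ have the properties found in Step 2, have the same sequence $\omega$, and satisfy
\begin{equation}\label{eq:smb}
\nu\{x'\mid x'[-t,0)=x[-t,0)\}=e^{-(h'+o(1))t}\qquad(t\to\infty).
\end{equation}

Let $-s_0<0$ be the first position of some long block. Inductively, let $-s_{j+1}$ be the first position of the nearest block to the left of $-s_j$ which is longer than the block starting at $-s_j$. The numbers $s_j$ depend only on $\omega$. By $(*)$, the word $x[-s_j,-s_i)$ is Lyndon for all $i<j$ and $\nu$-almost all $x$.

Choose a word $w_0$ such that $\nu\{x[-s_0,0)=w_0\}>0$. Put $t_j=s_j-s_0$ and
\[
T_j=\bigl\{w \bigm| \nu\{x[-s_j,0)=ww_0\}>0\bigr\}.
\]
Then (a) holds. For (b), let $c>0$ be the measure of the cylinder of $ww_0$, and let $\eta<\eta'<h'$. By \eqref{eq:smb}, for large $j$ at least half of this measure is carried by cylinders of length $s_j$ and measure at most $e^{-\eta's_j}$. There are at least $\frac c2e^{\eta's_j}$ of them, and this exceeds $e^{\eta t_j}$ for large $j$.
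\end{proof}

\subsection{Unitriangular sections}
Let $G$ be a pro-$p$ group with a finite generating set indexed by $\Sigma$, and put $\Lambda=\F_p[[G]]$. Sending each letter to the class of $g-1$, where $g$ is the corresponding generator, gives a surjection $\F_p\langle\Sigma\rangle\to\gr\Lambda$.

Call a word \emph{normal} if its image is not a linear combination of the images of larger words of the same length. The normal words give a basis of $\gr\Lambda$, and factors of normal words are normal.

Say that $u\in I^t$ \emph{has leading word} $v$ if $u+I^{t+1}$ is the image of a homogeneous polynomial of degree $t$ whose least word is $v$. If $v$ is normal, this implies $u\notin I^{t+1}$. For a Lyndon word $v$, evaluate the bracketing in (L2) as a group commutator. This gives an element $g_v\in G_{(|v|)}$ such that $g_v-1$ has leading word $v$.

Let $\UT_{n+1}(\F_p)$ be the group of lower unitriangular matrices. It is generated by the matrices $1+e_{s+1,s}$ with $1\leq s\leq n$.

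\begin{proposition}\label{prop:section}
Let $r,N\geq1$ satisfy $r<\lambda(G)^N$, let $y_1,\dots,y_r\in G_{(N)}$, and let $m,n\geq1$. Then there are $g_1,\dots,g_n\in G_{(m)}$ and a homomorphism
\[
\theta\colon\langle y_1,\dots,y_r,g_1,\dots,g_n\rangle\longrightarrow\UT_{n+1}(\F_p)
\]
with $\theta(y_l)=1$ for all $l$ and $\theta(g_s)=1+e_{s+1,s}$ for all $s$.
\end{proposition}

\begin{proof}
Choose $\varepsilon$ and $\eta$ with $(\log r)/N<\varepsilon<\eta<\log\lambda(G)$. After increasing $m$, we may assume that
\begin{equation}\label{eq:weights}
re^{-\varepsilon N}+ne^{-\varepsilon m}<1 .
\end{equation}
By \eqref{eq:fekete}, Lemma~\ref{lem:words} applies to the set of normal words and to $\eta$. Let $t_j$ and $T_j$ be as in that lemma. Fix a non-principal ultrafilter $\mathcal U$ on $\mathbb N$.

\smallskip\noindent\emph{Step 1: negligible polynomials.}
For $0\leq k\leq n$, let $E_k$ be the space of multilinear polynomials in the non-commuting variables $X_{k+1},\dots,X_n$ with coefficients in $\Lambda$. It is spanned by the expressions
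\[
a_0X_{\sigma(k+1)}a_1\cdots X_{\sigma(n)}a_{n-k}\qquad(a_s\in\Lambda),
\]
where $\sigma$ is a permutation of $\{k+1,\dots,n\}$. Formally, $E_k$ is a direct sum of copies of $\Lambda^{\otimes(n-k+1)}$, one for each $\sigma$. In particular $E_n=\Lambda$.

An element of $E_k$ has \emph{order at least $t$} if it is a sum of such expressions with $a_s\in I^{m_s}$ and $\sum m_s\geq t$. For $f\in E_k$ and $u\in\Lambda$, let $f(u)\in E_{k+1}$ be the result of substituting $u$ for $X_{k+1}$. Let $W_t\subseteq I^t$ be the span of the elements $g-1$ with $g\in G_{(t)}$.

We define subspaces $N_{k,i}\subseteq E_k$, for all $i\geq0$, by descending induction on $k$. Put $N_{n,i}=I^{t_i+1}$. For $k<n$, $f\in E_k$ and $j>i$, let $\rho_{i,j}(f)$ be the rank of the linear map
\[
W_{t_j-t_i}\longrightarrow E_{k+1}/N_{k+1,j},\qquad u\longmapsto f(u).
\]
Set
\[
N_{k,i}=\Bigl\{f\in E_k \Bigm| \lim_{j\to\mathcal U}e^{-\eta t_j}\rho_{i,j}(f)=0\Bigr\}.
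\]
This is a subspace, since rank is subadditive. By descending induction on $k$,
\begin{equation}\label{eq:order}
\text{every element of $E_k$ of order at least $t_i+1$ lies in $N_{k,i}$.}
\end{equation}
Indeed, for such an $f$ and $u\in W_{t_j-t_i}$, the element $f(u)$ has order at least $t_j+1$, so that $\rho_{i,j}(f)=0$. It also follows from \eqref{eq:order} that all the ranks $\rho_{i,j}(f)$ are finite.

\smallskip\noindent\emph{Step 2: no multilinear identity is negligible.}
Let $M=X_n\cdots X_1$. Let $q$ be the sum of $M$ and an $\F_p$-linear combination of the other orderings of $X_1,\dots,X_n$. We show that
\begin{equation}\label{eq:nonid}
q\notin N_{0,0}.
\end{equation}
This is the case $k=0$ of the following statement.

\emph{Let $0=i_0<\dots<i_k$. Let $v_k\cdots v_1\in T_{i_k}$, where $|v_s|=t_{i_s}-t_{i_{s-1}}$, and let $u_s\in I^{|v_s|}$ have leading word $v_s$. Then $q(u_1,\dots,u_k,X_{k+1},\dots,X_n)\notin N_{k,i_k}$.}

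We use descending induction on $k$. Let $k=n$. By Lemma~\ref{lem:words}(a), all the words $v_s$ and $v_{s+1}v_s$ are Lyndon. Hence $v_{s+1}<v_{s+1}v_s<v_s$. By (L1), $v_n\cdots v_1$ is strictly smaller than the concatenation of the $v_s$ in any other order. So it is a leading word of $q(u_1,\dots,u_n)$. As it is normal, $q(u_1,\dots,u_n)\notin I^{t_{i_n}+1}$.

Now let $k<n$, and write $f=q(u_1,\dots,u_k,X_{k+1},\dots,X_n)$. For large $j$, there are at least $e^{\eta t_j}$ words $v$ such that $v\,v_k\cdots v_1\in T_j$, and all of them are Lyndon. Let $u$ be a non-trivial linear combination of the corresponding elements $g_v-1$. Then $u$ has one of these words as leading word, so $f(u)\notin N_{k+1,j}$ by induction. Thus $\rho_{i_k,j}(f)\geq e^{\eta t_j}$ for all large $j$, and $f\notin N_{k,i_k}$.

\smallskip\noindent\emph{Step 3: the choice of $g_1,\dots,g_n$.}
Let $\calW_k$ be the set of words in the letters $Y_1,\dots,Y_r,X_1,\dots,X_n$ which contain each of $X_{k+1},\dots,X_n$ exactly once. We shall choose indices $0=i_0<i_1<\dots<i_n$, with $d_s:=t_{i_s}-t_{i_{s-1}}\geq m$, and elements $g_s\in G_{(d_s)}$.

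Suppose that these have been chosen for $s\leq k$. A word $w\in\calW_k$ then has a value $\ev_k(w)\in E_k$, obtained by substituting $y_l-1$ for $Y_l$ and $g_s-1$ for $X_s$, $s\leq k$. Define its \emph{$k$-weight} by giving $Y_l$ weight $N$, giving $X_s$ weight $d_s$ for $s\leq k$, and giving the other letters weight $0$. By \eqref{eq:order}, words of $k$-weight greater than $t_{i_k}$ have their values in $N_{k,i_k}$. We make the choices so that
\begin{equation}\tag{$P_k$}
\ev_k(M)\notin N_{k,i_k}+\operatorname{span}\{\ev_k(w)\mid w\in\calW_k,\ w\neq M\}.
\end{equation}
The words of $0$-weight $0$ in $\calW_0$ are the orderings of $X_1,\dots,X_n$. So $(P_0)$ follows from \eqref{eq:nonid}.

Assume $(P_k)$ for some $k<n$, and write $i=i_k$. Let $\Phi\subseteq E_k$ be the set of all elements
\[
\ev_k(M)-\sum_w c_w\ev_k(w)\qquad(c_w\in\F_p),
\]
where $w\neq M$ runs over the words in $\calW_k$ of $k$-weight at most $t_i$. The set $\Phi$ is finite, and by $(P_k)$ it does not meet $N_{k,i}$. Since $\mathcal U$ is a non-principal ultrafilter, there are $c>0$ and infinitely many $j$ such that
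\[
\rho_{i,j}(f)\geq ce^{\eta t_j}\qquad\text{for all }f\in\Phi .
\]

Let $V_j\subseteq E_{k+1}$ be spanned by the values of those words in $\calW_{k+1}$ which omit $X_{k+1}$ and have weight at most $t_j$. These values and weights do not depend on the choice of $g_{k+1}$ and $d_{k+1}$. By \eqref{eq:weights}, the sum of $e^{-\varepsilon\cdot\mathrm{weight}}$ over all words in $Y_1,\dots,Y_r,X_1,\dots,X_k$ converges. So $O(e^{\varepsilon t_j})$ of these words have weight at most $t_j$. The letters $X_{k+2},\dots,X_n$ can be inserted into such a word in at most $(t_j+n)^n$ ways. Therefore
\[
\dim V_j=O\bigl((t_j+n)^ne^{\varepsilon t_j}\bigr)=o(e^{\eta t_j}).
\]
We can thus fix $j$ such that $d:=t_j-t_i$ satisfies $d\geq m$ and $d>t_i$, and such that
\[
p^{\rho_{i,j}(f)-\dim V_j}>|\Phi|\qquad\text{for all }f\in\Phi .
\]
Note that $2d>t_j$.

For $f\in\Phi$, consider the map
\[
\psi_f\colon G_{(d)}\longrightarrow E_{k+1}/(N_{k+1,j}+V_j),\qquad g\longmapsto f(g-1).
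\]
We have $gg'-1\equiv(g-1)+(g'-1)\pmod{I^{2d}}$ for $g,g'\in G_{(d)}$. So \eqref{eq:order} shows that $\psi_f$ is a homomorphism which is trivial on $G_{(t_j+1)}$. Its image is a subgroup of an $\F_p$-vector space, and therefore equals the image of $W_d$. This has dimension at least $\rho_{i,j}(f)-\dim V_j$.

Each of the kernels thus has index greater than $|\Phi|$. Together they cannot cover the finite group $G_{(d)}/G_{(t_j+1)}$. Choose $g_{k+1}\in G_{(d)}$ outside all of them, and put $i_{k+1}=j$.

To verify $(P_{k+1})$, let $w\in\calW_{k+1}$.
\begin{itemize}
\item If $w$ omits $X_{k+1}$, its value lies in $N_{k+1,j}+V_j$.
\item If $X_{k+1}$ occurs at least twice, then $w$ has $(k+1)$-weight at least $2d>t_j$, so its value lies in $N_{k+1,j}$.
\item If $X_{k+1}$ occurs once, then $w\in\calW_k$ and its value is $\ev_k(w)(g_{k+1}-1)$. This lies in $N_{k+1,j}$ if the $k$-weight of $w$ exceeds $t_i$.
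\end{itemize}
A failure of $(P_{k+1})$ would therefore give $\psi_f(g_{k+1})=0$ for some $f\in\Phi$, contrary to our choice.

\smallskip\noindent\emph{Step 4: the homomorphism.}
Put $t=t_{i_n}$. The set $\calW_n$ consists of all words. So $(P_n)$ says that if a polynomial in $\F_p\langle Y_1,\dots,Y_r,X_1,\dots,X_n\rangle$ has its value in $I^{t+1}$, then its coefficient at $M$ is zero. These polynomials form an ideal. Multiplying on both sides by words, we see that their coefficients at all factors of $M$, including the empty one, are zero.

The representation $Y_l\mapsto0$, $X_s\mapsto e_{s+1,s}$ kills every word which is not a factor of $M$. It therefore factors through the subalgebra of $\Lambda/I^{t+1}$ generated by the images of the $y_l$ and the $g_s$. Restricting to the group generated by these elements gives $\theta$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:growth}}]
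Let $F$ be the free pro-$p$ group with basis $b_1,\dots,b_r$. A tuple $y=(y_1,\dots,y_r)$ in $G_{(N)}$ defines a homomorphism $\phi_y\colon F\to G$ with $\phi_y(b_l)=y_l$. For an open normal subgroup $U$ of $F$, let $O_U$ be the set of tuples $y$ such that $\ker\phi_y\leq U$.

By compactness, $y\in O_U$ if and only if $\phi_y^{-1}(G_{(t)})\leq U$ for some $t$. For fixed $t$, this condition depends only on $y$ modulo $G_{(t)}$. So $O_U$ is open.

To see that $O_U$ is dense, take any tuple $y$ and any $m\geq N$. Embed the finite $p$-group $F/U$ in some $\UT_{n+1}(\F_p)$, and let $g_1,\dots,g_n$ and $\theta$ be given by Proposition~\ref{prop:section}. Choose $k_l\in\langle g_1,\dots,g_n\rangle\leq G_{(m)}$ with $\theta(k_l)=b_lU$, and put $y'_l=y_lk_l$. Then $\theta\circ\phi_{y'}$ is the quotient map $F\to F/U$. Hence $y'\in O_U$, and $y'$ is congruent to $y$ modulo $G_{(m)}$.

The map $\phi_y$ is injective exactly when $y$ lies in each of the countably many sets $O_U$. Baire's theorem completes the proof.
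\end{proof}

\subsection{The Tits alternative}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:tits}}]
Put $d=\mathrm d(G)$ and $n=\cd(G)$. The algebra $H^\bullet(G)$ is a quotient of $\bigwedge^\bullet H^1(G)$. So its Hilbert series $h(t)$ is a polynomial of degree $n$, and $1\leq n\leq d$. Write
\[
h(-t)=\prod_{i=1}^n(1-\lambda_it),\qquad\lambda_i\in\mathbb C,\qquad \sum_{i=1}^n\lambda_i=d .
\]
By Theorem~\ref{thm:PV}, $\gr\F_p[[G]]\cong H^\bullet(G)^!$, and this algebra has Hilbert series $1/h(-t)$. Hence
\[
\lambda(G)=\max_i|\lambda_i|\geq d/n .
\]
If $n<d$, then Theorem~\ref{thm:growth} provides the free subgroup.

Suppose that $n=d$. Every non-zero ideal of an exterior algebra contains the top degree, so $H^\bullet(G)=\bigwedge^\bullet H^1(G)$. Then $\gr\F_p[[G]]$ is commutative, and $[G,G]\leq G_{(3)}$.

Let $\bar G=G/G^p$ if $p$ is odd and $\bar G=G/G^4$ if $p=2$, and put $K=[\bar G,\bar G]$. We have $K\leq\bar G_{(3)}\leq K^p[K,\bar G]$, which forces $K=1$. So $G$ is powerful. It is torsion-free because $\cd(G)$ is finite. Hence it is uniform.
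\end{proof}

The same reasoning applies whenever the Hilbert series is rational.

\begin{coro}\label{cor:rational}
Let $G$ be a finitely generated pro-$p$ group such that $\gr\F_p[[G]]$ has a rational Hilbert series. Then $G$ is $p$-adic analytic or contains a free non-abelian pro-$p$ subgroup. This applies to every finitely generated Koszul pro-$p$ group, for every prime $p$.
\end{coro}

\begin{proof}
If $\lambda(G)>1$, apply Theorem~\ref{thm:growth}. Otherwise the series has no pole in the open unit disc. Its coefficients are then polynomially bounded, and $G$ is $p$-adic analytic by Lazard's criterion.

If $G$ is Koszul, then $H^\bullet(G)$ is a finitely generated graded-commutative algebra, so its Hilbert series $h(t)$ is rational. By Theorem~\ref{thm:PV}, the Hilbert series of $\gr\F_p[[G]]$ is $1/h(-t)$.
\end{proof}

\end{document}
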